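\documentclass{amsart}

\usepackage[a4paper,hmargin=2.9cm,vmargin=4cm]{geometry}
\usepackage{amsfonts,amssymb,amstext}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ptl}{\partial}
\newcommand{\vol}{\mathcal{V}}
\newcommand{\tube}{\mathcal{T}}
\newcommand{\escpr}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Isoperimetric surfaces in lens spaces and Berger spheres]{Spheres and tori as isoperimetric surfaces \\ in lens spaces and Berger spheres}
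\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the isoperimetric problem in every lens space $L(p,q)$ of constant curvature. The solutions are geodesic balls, tubes about closed geodesics of length $2\pi/p$, and complements of balls, and the transition volume is given by an explicit equation. This was known for $p\leq 3$ and for $p$ large. We also treat the Berger metrics with shortened fibres on $\sph^3$ and on $L(p,1)$, which are the Riemannian metrics of the spherical Sasakian space forms of Webster curvature $\kappa>1$. For all of them we show that an isoperimetric surface is a rotational sphere or a torus. If the fibres are shorter than a universal constant we prove that the tori are vertical, which solves the problem in these spaces too.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}
\label{sec:intro}

The \emph{isoperimetric problem} asks for the regions of least perimeter among those with a given volume. Hurtado and Rosales \cite{hr} studied it in the Sasakian $3$-dimensional space forms. They constructed stable spheres of constant mean curvature (CMC) for the horizontal area, and conjectured that these are the solutions in the simply connected models $\mathbb{M}(\kappa)$. They also noticed, in \cite[Sect.~6]{hr}, that topology changes the picture: in a quotient whose vertical geodesics are closed, a vertical torus can beat the sphere of the same volume. The conjecture for the Heisenberg group $\mathbb{M}(0)$, due to Pansu, has recently been proved by Chen, Kao and Lien \cite{ckl}, and Espinar and Mira \cite{em} have solved the problem for the Riemannian metric of that group. In both results one family of spheres gives all the solutions. Much less is known when spheres and tori compete, even for the Riemannian area, and this competition is our subject.

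A Sasakian space form carries a canonical Riemannian metric. For $\mathbb{M}(1)$ it is the round metric of $\sph^3$, and for $\mathbb{M}(\kappa)$ with $\kappa>1$ it is a Berger metric whose Hopf fibres have been shortened. The quotients of $\sph^3$ by cyclic groups are the \emph{lens spaces} $L(p,q)$. For the round metric the expected solutions are geodesic balls, tubes about shortest closed geodesics, and their complements. Ritor\'e and Ros \cite{rr} proved this in $\rr\mathbb{P}^3=L(2,1)$. Morgan, Howe and Harman \cite{mhh} used symmetrization to show that certain tubes are solutions in some lens spaces. Viana \cite{viana} settled the case $p=3$ by means of the solution of the Willmore conjecture, and the case of large $p$ by a compactness argument. As far as we know the other cases were open. The difficulty is to rule out surfaces of genus $2$ and $3$, which could be minimizers for volumes between those of the balls and those of the tubes.

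Our main result, Theorem~\ref{th:lens}, is the complete solution. \emph{Let $p\geq 2$ and let $q$ be prime to $p$. There is an explicit volume $V_*$ such that the isoperimetric regions of volume $V$ in $L(p,q)$ are the geodesic balls for $V<V_*$, the tubes about closed geodesics of length $2\pi/p$ for $V_*<V<2\pi^2/p-V_*$, and the complements of balls for larger $V$. At the two transition volumes both adjacent types are solutions, and there are no others.}

The proof uses neither compactness nor the Willmore conjecture, and it does not distinguish cases according to $p$. It starts from three known tools. The first is the differential inequality of Bavard and Pansu \cite{bp} for the isoperimetric profile. The second is the bound $A\,(1+H^2)\leq 2\pi$ for the area of a stable surface of genus at least $2$, and the third is the flatness of stable tori, see \cite{rr} and \cite{ros}. These tools were combined by Hauswirth, P\'erez, Romon and Ros \cite{hprr} in flat manifolds, and by Viana \cite{viana} in lens spaces. Our contribution is Proposition~\ref{prop:key}. It shows that, once the profile satisfies the bound above, spheres cannot reappear before half of the total volume. The symmetry of the profile then gives
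\[
V\geq\Phi(A):=\tfrac12\Big(\sqrt{2\pi A}-\sqrt{A\,(2\pi-A)}\Big),
\]
an inequality in which the fundamental group does not appear. Every geodesic ball with $A\leq 2\pi$ violates it (Lemma~\ref{lem:ball}). So the balls can only be followed by tori, and a concavity argument shows that the tubes then remain optimal up to half of the volume.

Proposition~\ref{prop:key} also holds for the Berger metrics $g_\alpha$, where $\alpha=1/\kappa\in(0,1)$. Torralbo and Urbano \cite{tu} proved that the solutions in $(\sph^3,g_\alpha)$ are bounded by spheres when $1/3\leq\alpha<1$. They also observed that, for small $\alpha$, some vertical tori have less area than the spheres of the same volume. In Theorem~\ref{th:berger} we prove that, \emph{for all $\alpha\in(0,1)$ and $p\geq 1$, every isoperimetric surface of $(L(p,1),g_\alpha)$ is a rotational sphere or a torus, and the tori are vertical if the fibres are shorter than a universal constant}. In particular, this solves the problem in all Berger spheres with $\alpha$ small enough.

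We should say what is not proved here. For Berger metrics with fibres of intermediate length we do not show that the isoperimetric tori are always vertical. Also, all our results concern the Riemannian area. The horizontal area of \cite{hr} is the limit $\alpha\to\infty$, which lies outside our range.

The rest of the paper has six sections. Section~\ref{sec:prelim} fixes the notation and recalls the properties of the profile. In Section~\ref{sec:spheres} we estimate the area and the volume of the spheres and compare them with the tubes. Section~\ref{sec:stability} collects the consequences of stability. The key proposition is proved in Section~\ref{sec:key}. It is applied to lens spaces in Section~\ref{sec:lens} and to Berger metrics in Section~\ref{sec:berger}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Berger metrics and lens spaces}
\label{subsec:berger}

Let $g_1$ be the round metric on $\sph^3=\{(z,w)\in\mathbb{C}^2\,;\,|z|^2+|w|^2=1\}$, and let $\eta$ be the $1$-form dual to the Hopf field $\xi=(iz,iw)$. For $0<\alpha\leq 1$ we put
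\[
g_\alpha:=g_1+(\alpha-1)\,\eta\otimes\eta.
\]
The canonical metric of $\mathbb{M}(\kappa)$ in \cite{hr} is homothetic to $g_{1/\kappa}$. The Hopf map is a Riemannian submersion from $(\sph^3,g_\alpha)$ onto the sphere $\sph^2(4)$ of curvature $4$. Its fibres are geodesics of length $2\pi\sqrt{\alpha}$, tangent to the unit Killing field $T:=\xi/\sqrt{\alpha}$. If $N$ is a unit vector and $\nu:=\escpr{N,T}$, then
\begin{equation}
\label{eq:curv}
\sec(N^\perp)=\alpha+4\,(1-\alpha)\,\nu^2,\qquad \Ric(N,N)=4-2\alpha-4\,(1-\alpha)\,\nu^2\geq 2\alpha,
\end{equation}
see \cite{tu}.

Given coprime integers $p\geq 1$ and $q$, let $\Ga$ be the cyclic group of order $p$ generated by the isometry $(z,w)\mapsto(e^{2\pi i/p}z,e^{2\pi iq/p}w)$. Throughout the paper $M$ is the lens space $L(p,q):=\sph^3/\Ga$ with the metric $g_\alpha$. Its volume is
\[
\vol=\pi\ell,\qquad\text{where }\ \ell:=2\pi\sqrt{\alpha}/p.
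\]
For $0<r<\pi/2$, the \emph{tube} $\tube_r:=\{|w|<\sin r\}/\Ga$ has volume $\vol\sin^2r$. Its boundary is a torus of area $\vol\sin 2r$ and mean curvature $\cot 2r$. Thus the tube of volume $V$ has perimeter
\begin{equation}
\label{eq:tubeprofile}
J(V):=2\sqrt{V\,(\vol-V)}.
\end{equation}

\subsection{Isoperimetric regions}
\label{subsec:regions}

An \emph{isoperimetric region} is a set $\Om\subset M$ of least perimeter for its volume. We call $\Sg:=\ptl\Om$ an \emph{isoperimetric surface}. Such regions exist for all volumes $V\in(0,\vol)$, and $\Sg$ is a closed, embedded, smooth CMC surface, see \cite{ros}. We write $A$ for its area, $K$ for its Gauss curvature and $B$ for its shape operator. The mean curvature $H$ is the average of the principal curvatures for the inner unit normal $N$, and $\nu:=\escpr{N,T}$. The surface is \emph{stable}, which means that
\[
\mathcal{I}(u,u):=\int_\Sg\big\{|\nabla u|^2-\big(|B|^2+\Ric(N,N)\big)\,u^2\big\}\,d\Sg\geq 0\qquad\text{whenever }\int_\Sg u\,d\Sg=0.
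\]
Since $\Ric>0$, locally constant test functions show that $\Sg$ is connected. Hence $\Om$ is connected as well. Let $\gamma$ be the genus of $\Sg$. The Gauss equation and \eqref{eq:curv} give
\begin{equation}
\label{eq:potential}
|B|^2+\Ric(N,N)=4\,\big(1+H^2+(1-\alpha)\,\nu^2\big)-2K,
\end{equation}
and so, by the Gauss--Bonnet theorem,
\begin{equation}
\label{eq:total}
\int_\Sg\big(|B|^2+\Ric(N,N)\big)\,d\Sg=4A\,(1+H^2)+4\,(1-\alpha)\int_\Sg\nu^2\,d\Sg+8\pi\,(\gamma-1).
\end{equation}

\subsection{The isoperimetric profile}
\label{subsec:profile}

The \emph{profile} $I(V)$ is the least perimeter of a set of volume $V$. It is continuous on $[0,\vol]$, it satisfies $I(V)=I(\vol-V)$, and $I(V)=O(V^{2/3})$ as $V\to 0$. The \emph{deficit}
\[
D:=I^2-J^2
\]
is nonpositive and symmetric with respect to $\vol/2$. The next lemma follows the method of \cite{bp}, see also \cite{hprr} and \cite{viana}.

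\begin{lemma}
\label{lem:profile}
The following statements hold.
\begin{itemize}
\item[(i)] The function $I$ is concave. If an isoperimetric region has volume $V$ and mean curvature $H$, then $I'_+(V)\leq 2H\leq I'_-(V)$.
\item[(ii)] If no isoperimetric region with volume in $(a,b)$ is bounded by a sphere, then $D$ is concave on $[a,b]$.
\item[(iii)] If $D=0$ near $V$, and an isoperimetric region of volume $V$ has a boundary of genus $\gamma\geq 1$, then $\gamma=1$ and $(1-\alpha)\,\nu\equiv 0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an isoperimetric region of volume $V$, and write the area of the surfaces parallel to its boundary as a function $f$ of the enclosed volume. Then $f$ is smooth near $V$, $f\geq I$ and $f(V)=I(V)$. The variation formulas yield
\[
f'(V)=2H,\qquad f''(V)=-\frac{1}{A^2}\int_\Sg\big(|B|^2+\Ric(N,N)\big)\,d\Sg<0.
\]
A continuous function is concave if at every point it is touched from above by a smooth function with nonpositive second derivative there. This proves (i). Since $(J^2)''=-8$, equation \eqref{eq:total} gives
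\[
(f^2-J^2)''(V)=-\frac{8}{A}\left((1-\alpha)\int_\Sg\nu^2\,d\Sg+2\pi\,(\gamma-1)\right).
\]
This number is nonpositive if $\gamma\geq 1$, and $f^2-J^2$ touches $D$ from above at $V$. So (ii) holds. In the situation of (iii) the function $f^2-J^2$ has a local minimum at $V$, and the right-hand side must vanish.
\end{proof}

By concavity and symmetry, $I'_+\geq 0$ on $(0,\vol/2)$. Thus, after passing to the complement if necessary, we may assume that an isoperimetric region has $V\leq\vol/2$ and $H\geq 0$. \emph{We make this assumption from now on whenever $H$ is involved.} For $V\in(0,\vol/2]$ we define
\[
h(V):=\tfrac12\max\{I'_+(V),0\},\qquad W(V):=I(V)\,\big(1+h(V)^2\big).
\]
The function $W$ is right-continuous on $(0,\vol/2)$. By Lemma~\ref{lem:profile} (i), an isoperimetric region of volume $V$ satisfies
\begin{equation}
\label{eq:slopes}
W(V)\leq A\,(1+H^2)\leq I(V)\,\big(1+h(v)^2\big)\qquad\text{for all }v\in(0,V).
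\end{equation}

\section{The spheres and the tubes}
\label{sec:spheres}

In this section we also allow $\alpha=0$, by which we mean the product $\sph^2(4)\times\rr$. In that case we assume $H>0$. The CMC spheres in $(\sph^3,g_\alpha)$ and in $\sph^2(4)\times\rr$ are rotational, by the theorems of Hopf and of Abresch and Rosenberg \cite{ar}. Their areas were computed in \cite{pedrosa} and \cite{torralbo}. We need them in the following form.

\begin{lemma}
\label{lem:area}
Let $0\leq\alpha\leq 1$. A sphere of constant mean curvature $H$ has area $A$ given by
\begin{equation}
\label{eq:area}
A\,(1+H^2)=4\pi\Big(1-\sum_{j=1}^\infty\frac{k^{2j}}{4j^2-1}\Big),\qquad k^2:=\frac{1-\alpha}{1+H^2}.
\end{equation}
In particular $A\,(1+H^2)\geq 2\pi\,(2-k^2)\geq 2\pi\,(1+\alpha)$.
\end{lemma}

\begin{proof}
The sphere consists of two vertical graphs over a geodesic disc of $\sph^2(4)$. At distance $r$ from the centre of the disc, the first integral of the rotational CMC equation reads
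\[
\nu^2\,(1+\alpha\tan^2r)=1-H^2\tan^2r.
\]
The area is $2\pi\int|\nu|^{-1}\sin 2r\,dr$. Taking $|\nu|$ as the variable, we obtain
\[
A\,(1+H^2)=4\pi\,(1-k^2)\int_0^1\frac{d\nu}{(1-k^2\nu^2)^2}.
\]
Expanding in powers of $k^2$ gives \eqref{eq:area}. The inequalities follow from $\sum_{j\geq 1}(4j^2-1)^{-1}=1/2$.
\end{proof}

A sphere in $M$ lifts to $\sph^3$, so the lemma applies to it. Now consider the function
\[
\Phi(A):=\tfrac12\Big(\sqrt{2\pi A}-\sqrt{A\,(2\pi-A)}\Big),\qquad 0\leq A\leq 2\pi.
\]
Write $A=2\pi\sin^2\vartheta$ with $\vartheta\in[0,\pi/2]$, and put $s:=\sin\vartheta$ and $c:=\cos\vartheta$. Then
\begin{equation}
\label{eq:phi}
\Phi=\pi s\,(1-c),\qquad\frac{d\Phi}{d\vartheta}=\pi\,(1-c)\,(1+2c).
\end{equation}
In particular, $\Phi$ is increasing.

\begin{lemma}
\label{lem:ball}
Consider a ball of volume $V$ bounded by a CMC sphere of area $A$, with $H>0$. Suppose that either $\alpha=1$ and $A\leq 2\pi$, or $\alpha=0$ and $A<2\pi$. Then $V<\Phi(A)$.
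\end{lemma}

\begin{proof}
We parameterize the spheres by $x:=(1+H^2)^{-1}\in(0,1)$. Let $x_1$ be the parameter of the given sphere. For $\alpha=1$ we have $A(x)=4\pi x$. For $\alpha=0$, formula \eqref{eq:area} shows that $A(x)$ is concave on $[0,1]$, with $A(0)=0$ and $A(1)=2\pi>A(x_1)$. In both cases $A(x)$ is increasing on $[0,x_1]$, so we may use $\vartheta$ as the parameter on this range.

As $k^2\leq x$, Lemma~\ref{lem:area} gives $2\pi\,(1-c^2)=A\geq 2\pi x\,(2-x)$. This means that $c\leq 1-x$, and hence $H^2\geq c/(1-c)$. Along the family we have $dA=2H\,dV$. Therefore, for $0<\vartheta<\pi/2$,
\[
\frac{dV}{d\vartheta}=\frac{2\pi sc}{H}\leq 2\pi\,(1-c)\,\sqrt{c\,(1+c)}<\pi\,(1-c)\,(1+2c)=\frac{d\Phi}{d\vartheta}.
\]
Both $V$ and $\Phi$ tend to zero with $\vartheta$, and the claim follows.
\end{proof}

We finish the section by comparing balls and tubes for the round metric. A geodesic ball of radius $r$ in $\sph^3$ has volume $V(r)=\pi\,(2r-\sin 2r)$ and perimeter $A(r)=4\pi\sin^2r$. We write $I_b$ for the perimeter as a function of the volume. This function is concave, since $I_b'=2\cot r$.

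\begin{lemma}
\label{lem:transition}
Let $\alpha=1$ and $p\geq 2$. The equation
\begin{equation}
\label{eq:transition}
2r-\sin 2r+\frac{4\sin^4r}{2r-\sin 2r}=\frac{2\pi}{p}
\end{equation}
has a unique solution $r_*\in(0,\pi)$. Put $V_*:=V(r_*)$. Then:
\begin{itemize}
\item[(i)] $I_b<J$ on $(0,V_*)$, $I_b(V_*)=J(V_*)$, and $I_b>J$ on $(V_*,\vol)$;
\item[(ii)] $r_*<\pi/p$, and all balls of radius $r\leq r_*$ in $\sph^3$ project injectively to $M$;
\item[(iii)] $V_*<\vol/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta(r):=V(r)+A(r)^2/(4V(r))$. Equation \eqref{eq:transition} says that $\Theta(r)=\vol$, and by \eqref{eq:tubeprofile} the inequality $I_b<J$ is equivalent to $\Theta<\vol$. With $u:=A/(2V)$ we have
\[
\Theta'=A\,(1+2u\cot r-u^2)=A\,\big(\cot(r/2)-u\big)\,\big(\tan(r/2)+u\big).
\]
The inequality $u<\cot(r/2)$ is equivalent to $\sin r<r$. So $\Theta$ increases on $(0,\pi)$, from $0$ to $2\pi^2$. This proves the existence and uniqueness of $r_*$, as well as (i).

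For $r\in(0,\pi/2]$, the inequality $\Theta(r)>2\pi r$ reduces to $\sin r>r\cos r$. Thus $\Theta(\pi/p)>\vol$, and $r_*<\pi/p$. A nontrivial element of $\Ga$ moves every point a distance at least $2\pi/p$, which gives (ii).

Finally, for $r=3\pi/8$ we have $V(r)=\pi\,(3\pi/4-\sqrt{2}/2)>\pi^2/2\geq\vol/2$ and $A(r)=\pi\,(2+\sqrt{2})>2V(r)$. Since $I_b(V)/V$ is nonincreasing, we get $I_b(\vol/2)>\vol=J(\vol/2)$. This proves (iii).
\end{proof}

\section{Stability properties of isoperimetric surfaces}
\label{sec:stability}

The results of this section are known, and we include their short proofs. The first one goes back to Hersch \cite{hersch} and to Yang and Yau \cite{yy}. For its use with stable surfaces see \cite{rr}, \cite{ros} and \cite{tu}.

\begin{lemma}
\label{lem:hersch}
An isoperimetric surface of genus $\gamma\geq 2$ satisfies $A\,(1+H^2)\leq 2\pi$. The inequality is strict if $\alpha<1$.
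\end{lemma}

\begin{proof}
By Brill--Noether theory there is a nonconstant holomorphic map from $\Sg$ to the unit sphere of $\rr^3$ with degree $d\leq\lfloor(\gamma+3)/2\rfloor$. By Hersch's lemma we can compose it with a M\"obius transformation so that its three components have mean zero. We add the stability inequalities for the components and use \eqref{eq:total}, to obtain
\[
A\,(1+H^2)+(1-\alpha)\int_\Sg\nu^2\,d\Sg\leq 2\pi\,(d+1-\gamma)\leq 2\pi.
\]
Moreover $\nu\not\equiv 0$, since otherwise $T$ would be a tangent field on $\Sg$ without zeros.
\end{proof}

The assertion about tori in the next lemma is due to Ritor\'e and Ros \cite{rr}.

\begin{lemma}
\label{lem:low}
Let $\alpha=1$, and let $\Om$ be an isoperimetric region of volume $V\leq\vol/2$ with $H\geq 0$. If $\Sg$ is a sphere, then $\Om$ is a geodesic ball and $I(V)=I_b(V)$. If $\Sg$ is a torus, then $\Om$ is a tube about a closed geodesic of length $2\pi/p$ and $I(V)=J(V)$.
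\end{lemma}

\begin{proof}
Suppose first that $\Sg$ is a torus. Its Hopf differential is holomorphic and not identically zero, so it has no zeros. Put $b^2:=4\,(1+H^2)$. We can then write the induced metric as $b^{-2}e^{2\omega}\,ds_0^2$, where $ds_0^2$ is flat and $4K=b^2\,(1-e^{-4\omega})$. In terms of $ds_0^2$, and by \eqref{eq:potential},
\[
\Delta\omega+\sinh\omega\cosh\omega=0,\qquad\mathcal{I}(u,u)=\int\big(|\nabla u|^2-u^2\cosh 2\omega\big).
\]
If $\omega\not\equiv 0$, then the first equation shows that $\omega$ changes sign. We also have
\[
(\Delta+\cosh 2\omega)\sinh\omega=\big(|\nabla\omega|^2+\sinh^2\omega\big)\sinh\omega.
\]
Hence $\mathcal{I}$ is negative on both the positive and the negative part of $\sinh\omega$. A nontrivial combination of these two functions has mean zero, which contradicts stability. So $\omega\equiv 0$, and $\Sg$ is flat with constant principal curvatures.

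Let $\widetilde{\Sg}$ be a component of the preimage of $\Sg$ in $\sph^3$. It is a round sphere by Hopf's theorem, or a product of two circles by the previous paragraph. Let $E$ be the side of $\widetilde{\Sg}$ into which the inner normal points. It is a geodesic ball or a tube about a great circle, and its volume is at most $\pi^2$ because $H\geq 0$. No other component $\sigma(\widetilde{\Sg})$, $\sigma\in\Ga$, meets $E$. Otherwise $\sigma(E)$ would be compactly contained in $E$, or it would contain a neighbourhood of $\sph^3\setminus E$, and in neither case could it have the same volume as $E$. Thus $E$ is a component of the preimage of $\Om$, and $\Om=E/\Ga'$, where $\Ga'$ is the stabilizer of $E$.

If $E$ is a ball, then $\Ga'$ fixes its centre, so $\Ga'$ is trivial. If $E$ is a tube and $\Ga'$ has order $m$, then
\[
A^2=4V\,(2\pi^2/m-V)\geq J(V)^2,
\]
with equality only for $m=p$. Since $A\leq J(V)$, we get $m=p$. The core of $E$ then projects onto a closed geodesic of length $2\pi/p$.
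\end{proof}

\section{A volume bound from the profile}
\label{sec:key}

By \eqref{eq:slopes} and Lemma~\ref{lem:hersch}, an isoperimetric surface of genus at least $2$ can occur only at a volume where $W\leq 2\pi$. In this section we study such volumes, for any $\alpha\in(0,1]$ and any $p$ and $q$. We use the function $G:=I\,h\geq 0$. On $(0,\vol/2)$ it satisfies
\begin{equation}
\label{eq:G}
G(v)=\tfrac14\,(I^2)'_+(v)=\tfrac14\,D'_+(v)+\vol-2v,
\end{equation}
and on $(0,\vol/2]$ we have $G^2+I^2=I\,W$.

\begin{lemma}
\label{lem:monotone}
If $D$ is concave on $[a,b]\subset(0,\vol/2]$, then $W$ is nonincreasing on $[a,b)$.
\end{lemma}

\begin{proof}
By \eqref{eq:G} the function $G(v)+2v$ is nonincreasing on $[a,b)$. So $dG\leq-2\,dv$ as measures. Since $G\geq 0$, we obtain
\[
d(G^2)=\big(G(v^-)+G(v^+)\big)\,dG\leq-4G\,dv=-d(I^2).
\]
Hence $I\,W$ is nonincreasing. The claim follows because $I$ is positive and nondecreasing.
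\end{proof}

\begin{proposition}
\label{prop:key}
Suppose that $V\in(0,\vol/2]$ satisfies $W(V)\leq 2\pi$. Then:
\begin{itemize}
\item[(i)] no isoperimetric region with volume in $(V,\vol-V)$ is bounded by a sphere;
\item[(ii)] $V\geq\Phi(I(V))$, and the inequality is strict if $W(V)<2\pi$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that (i) fails. By symmetry, there are isoperimetric regions bounded by spheres with volume in $(V,\vol/2]$. Let $U$ be the infimum of their volumes. Choose such regions with volumes $U_j\to U$, where $U_j\geq U$ and $U_j>V$. Lemma~\ref{lem:area} and \eqref{eq:slopes} give
\begin{equation}
\label{eq:return}
2\pi\,(1+\alpha)\leq I(U_j)\,\big(1+h(v)^2\big)\qquad\text{for all }v\in(0,U_j).
\end{equation}
If $U=V$, we take $v=V$ and let $j\to\infty$. If $U>V$, then $D$ is concave on $[V,U]$ by Lemma~\ref{lem:profile} (ii), so $W\leq W(V)$ on $[V,U)$ by Lemma~\ref{lem:monotone}. In this case we let $j\to\infty$ in \eqref{eq:return}, and then $v\uparrow U$. Both cases lead to $2\pi\,(1+\alpha)\leq W(V)\leq 2\pi$, a contradiction.

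To prove (ii) we write $A=I(V)$, $G=G(V)$ and $W=W(V)$. We claim that
\begin{equation}
\label{eq:half}
\vol-2V\leq G.
\end{equation}
This is trivial for $V=\vol/2$. If $V<\vol/2$, then $D$ is concave on $[V,\vol-V]$, by (i) and Lemma~\ref{lem:profile} (ii). It takes the same value at both endpoints, so $D'_+(V)\geq 0$. Now \eqref{eq:half} follows from \eqref{eq:G}.

Comparison with the tube of volume $V$ and \eqref{eq:half} give $A^2\leq 4V\,(\vol-V)\leq 4V\,(V+G)$. Therefore
\[
(2V+G)^2\geq A^2+G^2=AW.
\]
Since $G^2=A\,(W-A)$, we conclude that
\begin{equation}
\label{eq:final}
2V\geq\sqrt{AW}-\sqrt{A\,(W-A)}.
\end{equation}
The right-hand side is strictly decreasing in $W\geq A$, and it equals $2\Phi(A)$ for $W=2\pi$. This proves (ii).
\end{proof}

\begin{remark}
\label{re:tubes}
The estimate is sharp for tubes. For $\tube_r$ with $r\leq\pi/4$, equality holds in \eqref{eq:final} if we take $V=\vol\sin^2r$, $A=\vol\sin 2r$ and $W=A\,(1+H^2)=\vol/\sin 2r$. In particular, if $\sin 2r>\ell/2$, then $A\,(1+H^2)<2\pi$ and $V>\Phi(A)$.
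\end{remark}

\section{The isoperimetric problem in lens spaces}
\label{sec:lens}

We can now prove the main result. Recall that $V_*$ was defined in Lemma~\ref{lem:transition}, and that $\vol=2\pi^2/p$ for the round metric.

\begin{theorem}
\label{th:lens}
Let $M=L(p,q)$, $p\geq 2$, be a lens space of constant curvature $1$. The isoperimetric regions of volume $V$ in $M$ are exactly the following:
\begin{itemize}
\item[(i)] the geodesic balls, if $0<V<V_*$;
\item[(ii)] the tubes about closed geodesics of length $2\pi/p$, if $V_*<V<\vol-V_*$;
\item[(iii)] the complements of geodesic balls, if $\vol-V_*<V<\vol$;
\item[(iv)] the regions of both adjacent types, if $V=V_*$ or $V=\vol-V_*$.
\end{itemize}
In particular, $I=\min\{I_b,J\}$ on $(0,\vol/2]$.
\end{theorem}

\begin{proof}
Some isoperimetric surface is a sphere. Otherwise $D$ would be concave on $[0,\vol]$. Being nonpositive and zero at the endpoints, it would vanish identically, which is incompatible with $I(V)=O(V^{2/3})$. Let $V_s$ be the supremum of the volumes in $(0,\vol/2]$ of the isoperimetric regions bounded by spheres. By Lemma~\ref{lem:low} and continuity, $I(V_s)=I_b(V_s)$. We claim that
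\begin{equation}
\label{eq:last}
W(V_s)>2\pi.
\end{equation}
If not, then $I(V_s)\leq 2\pi$, and Proposition~\ref{prop:key} (ii) gives $V_s\geq\Phi(I_b(V_s))$. This contradicts Lemma~\ref{lem:ball} for the geodesic ball of volume $V_s$ in $\sph^3$, which has $H>0$ because $V_s<\pi^2$.

Suppose that an isoperimetric region of volume $V\leq\vol/2$ has a boundary of genus at least $2$. Then $W(V)\leq 2\pi$, by \eqref{eq:slopes} and Lemma~\ref{lem:hersch}. Proposition~\ref{prop:key} (i) implies $V_s\leq V$, and \eqref{eq:last} implies $V_s\neq V$. So $V$ is an interior point of $[V_s,\vol-V_s]$. On this interval $D$ is concave by Lemma~\ref{lem:profile} (ii).

By \eqref{eq:last} and right-continuity, $W>2\pi$ on some interval $(V_s,V_s+\varepsilon)$. For these volumes an isoperimetric surface is not a sphere, and its genus is less than $2$. So it is a torus, and $D=0$ on $(V_s,V_s+\varepsilon)$ by Lemma~\ref{lem:low}. A nonpositive concave function with an interior zero vanishes identically. Thus $D=0$ near $V$, and this contradicts Lemma~\ref{lem:profile} (iii).

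We have shown that every isoperimetric surface is a sphere or a torus. By Lemma~\ref{lem:low}, up to taking complements, an isoperimetric region of volume $V\leq\vol/2$ is a ball of perimeter $I_b(V)$, or a tube of perimeter $J(V)$ about a closed geodesic of length $2\pi/p$. Such tubes exist for all volumes. The complement of one of them is again such a tube, about the image of the polar great circle. Lemma~\ref{lem:transition} tells us which of the two perimeters is smaller, and it ensures that the balls are embedded in $M$ when $V\leq V_*$. The statement follows.
\end{proof}

\begin{corollary}
Let $p\geq 2$. A closed embedded surface that divides $L(p,q)$ into two parts of equal volume has area at least $2\pi^2/p$, with equality only for quotients of the Clifford torus. The Cheeger constant of $L(p,q)$ equals $2$.
\end{corollary}

\begin{proof}
Since $V_*<\vol/2$, we have $I(\vol/2)=J(\vol/2)=\vol$. As $I$ is concave, the minimum of $I(V)/V$ on $(0,\vol/2]$ is attained at $\vol/2$.
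\end{proof}

\begin{remark}
The solution does not depend on $q$. Equation \eqref{eq:transition} gives $r_*\sim 2\pi/(3p)$ as $p\to\infty$. In this limit the tube of volume $V_*$ has $A\,(1+H^2)\to 9\pi/4$. The margin $9\pi/4>2\pi$ is the one available at the transition from spheres to cylinders in flat manifolds, compare \cite{hprr}.
\end{remark}

\section{The isoperimetric problem for Berger metrics}
\label{sec:berger}

In this section $0<\alpha<1$ and $M=L(p,1)$, with $p\geq 1$. Then $M$ is homogeneous, and the Hopf map induces a Riemannian submersion $\mathcal{F}:M\to\sph^2(4)$ whose fibres are closed geodesics of length $\ell$. The tubes $\tube_r$ and their images under isometries are the preimages of the geodesic discs. We call them \emph{vertical tubes}.

Let $I_0$ be the profile of $\sph^2(4)\times\sph^1(\ell)$, where $\sph^1(\ell)$ is the circle of length $\ell$. This product also has volume $\vol$. We use two published results.

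\begin{itemize}
\item[(a)] \emph{Symmetrization} \cite{mhh}. Given a region of $M$, replace its intersection with each fibre by a centred arc of the same length in $\sph^2(4)\times\sph^1(\ell)$. This preserves the volume and does not increase the perimeter. Hence $I_0\leq I$.
\item[(b)] \emph{The product case} \cite{pr}. An isoperimetric region of $\sph^2(4)\times\sph^1(\ell)$ is a ball bounded by a rotational CMC sphere, the complement of such a ball, the product of a geodesic disc with $\sph^1(\ell)$, or a slab bounded by two slices. An isoperimetric region of $\rr^2\times\sph^1(L)$ is a round ball or the product of a disc with $\sph^1(L)$.
\end{itemize}

In $\sph^2(4)\times\sph^1(\ell)$, a region of volume $V$ of the third type has perimeter $J(V)$, and a slab has perimeter $2\pi$.

\begin{lemma}
\label{lem:product}
Let $V\in(0,\vol/2]$. If $I(V)<2\pi$ and $V>\Phi(I(V))$, then $D=0$ near $V$.
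\end{lemma}

\begin{proof}
For $U$ close to $V$ we have $I_0(U)\leq I(U)<2\pi$ and
\[
\min\{U,\vol-U\}>\Phi(I(U))\geq\Phi(I_0(U)).
\]
So an isoperimetric region of volume $U$ in the product is not a slab. By Lemma~\ref{lem:ball}, it is neither a ball nor the complement of a ball. Hence $J(U)=I_0(U)\leq I(U)\leq J(U)$.
\end{proof}

\begin{theorem}
\label{th:berger}
Let $M=(L(p,1),g_\alpha)$ with $p\geq 1$ and $0<\alpha<1$, and let $\ell=2\pi\sqrt{\alpha}/p$.
\begin{itemize}
\item[(i)] Every isoperimetric surface of $M$ is a rotational CMC sphere or a torus.
\item[(ii)] If $\ell<2$ and $\sin 2r>\ell/2$, then the isoperimetric regions of volume $\vol\sin^2r$ are exactly the vertical tubes of that volume.
\item[(iii)] There is $\ell_0>0$, independent of $\alpha$ and $p$, such that if $\ell\leq\ell_0$ then every isoperimetric region of $M$ is a vertical tube or is bounded by a rotational CMC sphere.
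\end{itemize}
\end{theorem}

\begin{proof}
(i) Suppose that an isoperimetric region of volume $V\leq\vol/2$ has a boundary of genus at least $2$. By \eqref{eq:slopes} and Lemma~\ref{lem:hersch} we have $I(V)\leq W(V)<2\pi$. Proposition~\ref{prop:key} gives $V>\Phi(I(V))$. So $D=0$ near $V$ by Lemma~\ref{lem:product}, and this contradicts Lemma~\ref{lem:profile} (iii). The spheres are rotational by \cite{ar}.

(ii) We may assume $r\leq\pi/4$. Let $V=\vol\sin^2r$. We have $I(V)\leq J(V)\leq\pi\ell<2\pi$, and Remark~\ref{re:tubes} gives $V>\Phi(J(V))\geq\Phi(I(V))$. So $I=J$ near $V$, and the vertical tubes of volume $V$ are solutions. Since $I$ is differentiable at $V$, any solution of this volume has the same area and mean curvature as $\tube_r$. In particular $A\,(1+H^2)<2\pi$, so its boundary is not a sphere by Lemma~\ref{lem:area}. By Lemma~\ref{lem:profile} (iii) it has $\nu\equiv 0$. It is therefore the preimage of a closed curve of constant geodesic curvature in $\sph^2(4)$, that is, of a circle.

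(iii) We use a blow-up argument of the kind employed in \cite{viana}. Suppose that the statement fails. Then there are manifolds $M_j$ with $\ell_j\to 0$, and isoperimetric regions $\Om_j\subset M_j$ of volumes $V_j\leq\vol_j/2$, whose boundaries $\Sg_j$ are tori with $\nu_j\not\equiv 0$. Write $V_j=\vol_j\sin^2r_j$ with $r_j\leq\pi/4$. By (ii) we have $\sin 2r_j\leq\ell_j/2$, and so $V_j\leq\pi\ell_j^3/8$.

Rescale $M_j$ so that $\Om_j$ has volume $1$. The curvature of the base and the bundle curvature then tend to zero. The total volume tends to infinity, and the length of the fibres is at least $(8/\pi)^{1/3}$. By homogeneity, after passing to a subsequence and for any choice of base points, the manifolds and their fibrations converge smoothly to $\rr^3$ or to $\rr^2\times\sph^1(L)$ for some $L>0$. In particular the areas $A_j$ of $\Sg_j$ are bounded.

The concavity of the profile gives $0\leq 2H_j\leq A_j$. It also gives
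\[
A_j\leq P(F)+A_j\,|F\triangle\Om_j|
\]
for every set $F$ of at most half the total volume, where $P$ is the perimeter. Thus the sets $\Om_j$ are almost minimizers of the perimeter with uniform constants, and the usual density estimates and regularity theory apply, see \cite[Part~III]{maggi}. The surfaces $\Sg_j$ are connected and have bounded area, so their diameters are bounded. We take the base points on $\Sg_j$. The complement of a suitable neighbourhood of fixed size of the base point is connected, misses $\Sg_j$, and has volume tending to infinity. Hence $\Om_j$ lies in that neighbourhood. A subsequence therefore converges to a bounded region $\Om$ of volume $1$, and $\Sg_j\to\ptl\Om$ smoothly. The region $\Om$ is isoperimetric, because a bounded smooth competitor can be transplanted to $M_j$ with an error in volume and area that tends to zero.

The surface $\ptl\Om$ is a torus. So the limit space is $\rr^2\times\sph^1(L)$, and by (b) the region $\Om$ is the product of a disc of some radius $R$ with $\sph^1(L)$. Comparison with a round ball gives $R\geq 2L/9>L/(2\pi)$.

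As $T$ is a Killing field, $\nu_j$ is a Jacobi function on $\Sg_j$. After normalizing in $L^2$ and passing to a subsequence, these functions converge smoothly to a nonzero solution $\varphi$ of $\Delta\varphi+R^{-2}\varphi=0$ on the flat torus $\ptl\Om$. Since $R>L/(2\pi)$, separation of variables shows that $\varphi=a\cos\theta+b\sin\theta$, where $\theta$ is the polar angle about the axis of $\Om$. On the other hand, for every smooth function $\psi$ on the base the field $(\psi\circ\mathcal{F})\,T$ is divergence free, and so
\[
\int_{\Sg_j}(\psi\circ\mathcal{F})\,\nu_j\,d\Sg_j=0.
\]
We choose functions $\psi$ that converge to the two coordinates of $\rr^2$ centred at the axis. In the limit, $\varphi$ is orthogonal to $\cos\theta$ and $\sin\theta$. Hence $\varphi=0$, a contradiction.
\end{proof}

Statement (ii) uses only symmetrization and the product case, in the spirit of \cite{mhh}. The new points are (i) and the transition from spheres to tubes in (iii).

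We close with the question left open by Theorem~\ref{th:berger}. Is every stable CMC torus in $(L(p,1),g_\alpha)$, $0<\alpha<1$, the boundary of a vertical tube? This would be the Berger analogue of the result of Ritor\'e and Ros recalled in Lemma~\ref{lem:low}. By statement (i), a positive answer would solve the isoperimetric problem in all these spaces.

\end{document}
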